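\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ab}{\operatorname{ab}}

\begin{document}

\title[Toral translations, linear complexity and aperiodic order]{Codings of linear complexity for all toral translations and a Brjuno classification of aperiodic order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37B10, 52C23, 68R15, 11J70, 11K38}

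\begin{abstract}
We show that every minimal translation of a torus, of any dimension $d$, has a natural coding by a subshift on $d+1$ letters with at most $Cn$ words of length $n$, where $C$ depends only on $d$. All cylinders of this coding are bounded remainder sets. Such analogues of Sturmian subshifts were known for almost every translation when $d=2$, and for special families. More generally, a minimal group rotation is a factor of a minimal subshift of linear complexity exactly when the group is finite-dimensional. We also determine the arithmetic obstruction to repetitivity. A toral translation is a factor of a linearly repetitive subshift if and only if it satisfies the Brjuno condition, and of a polynomially repetitive subshift if and only if it satisfies the P\'erez-Marco condition.
\end{abstract}

\maketitle

\section{Introduction and outline}

\subsection{Introduction}

Gr\"oger, Kesseb\"ohmer, Mosbach, Samuel and Steffens \cite{GKMSS} classified Sturmian subshifts by the speed at which their words recur, and matched the classes with Jarn\'{\i}k sets of slopes. They proposed carrying this theory over to $S$-adic subshifts governed by multidimensional continued fractions. Two questions underlie any such extension. Does a given slope in higher dimension possess an analogue of the Sturmian subshift at all? And which degrees of aperiodic order does its arithmetic permit? We answer the first question for every slope in every dimension, and the second for linear and polynomial repetitivity. The main difficulty is that a slope may come extremely close to a rational hyperplane at infinitely many scales.

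The Sturmian subshift of slope $\theta$ combines three properties \cite{MH}.
\begin{enumerate}[leftmargin=2.5em]
\item It codes the rotation by $\theta$, viewed as an exchange of pieces of a fundamental domain.
\item The number of occurrences of a word in a segment differs from its expected value by a bounded amount.
\item The number $p(n)$ of its words of length $n$ grows linearly.
\end{enumerate}
To find subshifts with these properties for the translations of a $d$-dimensional torus is a long-standing problem which goes back to Rauzy; see the introductions of \cite{BST23,PFN}. The obvious polytopal codings do not have the third property. Cubic billiard words typically have complexity of order $n^{d}$ \cite{AMST,Bar}, and the codings which Chevallier \cite{Che} constructed for all minimal translations of the two-dimensional torus have quadratic complexity.

Rauzy \cite{Rau} obtained complexity $2n+1$ for one cubic translation by using pieces with fractal boundary. The words of Arnoux and Rauzy \cite{AR} extend this example, but their slopes form a null set and they can be unbalanced \cite{CFZ}. To our knowledge, the strongest general results are those of Pytheas Fogg and No\^us \cite{PFN} and of Berth\'e, Steiner and Thuswaldner \cite{BST23}; see also \cite{BST19,CLL}. They show that almost every translation of the two-dimensional torus has a natural coding of complexity $2n+1$. In \cite{BST23} the first two properties are also obtained for almost every translation in dimension three. These works fix a continued fraction algorithm and require its second Lyapunov exponent to be negative. This leaves out a null set of slopes, and numerical evidence indicates that the requirement fails for the classical algorithms in high dimension \cite{BST21}.

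In Theorem~\ref{thm:main} we obtain all three properties for every minimal translation in every dimension, with a complexity bound which is uniform in the translation. We keep the $S$-adic framework of the works above, but replace the fixed algorithm by an induction on the dimension. At each scale we choose a lattice basis which is closer to the line of the given slope by a fixed factor. The basis vectors can be very long only if the slope is very close to a rational hyperplane of bounded height. In that case the theorem in one dimension less supplies words of linear complexity which follow the line for the required time. These words pass through all lattice points near the line, and this forces the coding to be one-to-one almost everywhere. The same construction identifies the group rotations which are factors of minimal subshifts of linear complexity (Theorem~\ref{thm:groups}).

We then turn to the repetitive function $R$. A Sturmian subshift satisfies $R(n)=O(n)$ exactly when its slope has bounded continued fraction entries \cite{MH}. For $\alpha>1$, the slopes for which $\limsup R(n)/n^{\alpha}$ is positive and finite form a set of Hausdorff dimension $2/(\alpha+1)$ \cite{GKMSS}. Theorem~\ref{thm:brjuno} determines which restrictions remain when all balanced subshifts of a given slope compete. They are two conditions familiar from small divisor theory, those of Brjuno \cite{Brj} and P\'erez-Marco \cite{PM}. The closest earlier result is the criterion of Bressaud, Durand and Maass \cite{BDM}, which describes the continuous eigenvalues of a given linearly recurrent system by the convergence of a series. Our necessity proof is a variant of that idea. The resulting arithmetic characterisation appears to be new even for $d=1$.

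We leave two questions open. Our complexity constant is large, and we do not decide whether the least conceivable complexity $dn+1$ \cite{BB,Tij} is attained for every slope. Nor do we claim that the subshifts constructed for Theorem~\ref{thm:brjuno} are natural codings.

\subsection{Outline}

Section~\ref{sec:def} fixes the terminology for slopes, subshifts and codings, and Section~\ref{sec:main} states the results. Section~\ref{sec:prelim} lists the classical theorems which we use, and then constructs lattice bases, substitutions and their limit words. Section~\ref{sec:proofs} assembles the proofs.

\section{Notation and Definitions}\label{sec:def}

\subsection{Slopes and Diophantine conditions}\label{sec:slopes}

We write $\|\cdot\|$ for the maximum norm on $\R^{k}$, $e_{1},\dots,e_{k}$ for the standard basis, and $h(x)\coloneqq x_{1}+\dots+x_{k}$. A vector is \emph{positive} if all its entries are positive, and \emph{independent} if its entries are linearly independent over $\Q$. For $k=d+1\geq 2$, a \emph{slope} is a positive independent $\lambda\in\R^{k}$ with $h(\lambda)=1$. The set of slopes is denoted by $\Delta_{k}$. Put
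\[
E\coloneqq\ker h,\qquad \Gamma\coloneqq E\cap\Z^{k},\qquad
\T\coloneqq\{x\in\R^{k}/\Z^{k}\colon h(x)\in\Z\}\cong E/\Gamma,
\]
and let $T_{\lambda}\colon\T\to\T$ be the translation by $\lambda$.

Forgetting the last coordinate identifies $T_{\lambda}$ with the minimal translation of $\R^{d}/\Z^{d}$ by $(\lambda_{1},\dots,\lambda_{d})$. Conversely, every minimal translation by some $\theta\in\R^{d}/\Z^{d}$ is of this form up to a group automorphism. This is clear for $d=1$. For $d\geq 2$, add a suitable integer multiple of $\theta_{2}$ to $\theta_{1}$, and then multiples of the new $\theta_{1}$ to the other coordinates, so that all coordinates lie in $(0,1/k)$ modulo one.

For an independent vector $\lambda$, a number $L\geq1$ and an integer $j\geq0$, set
\[
\omega_{\lambda}(L)\coloneqq\min\{|\ell\cdot\lambda|\colon \ell\in\Z^{k},\ 0<\|\ell\|\leq L\}
\quad\text{and}\quad W_{j}\coloneqq 3/\omega_{\lambda}(2^{j}).
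\]
For a slope, the sequence $(W_{j})$ is non-decreasing and $W_{0}>6$.

\begin{definition}
A slope satisfies the \emph{Brjuno condition} if $\sum_{j}2^{-j}\ln W_{j}<\infty$, and the \emph{P\'erez-Marco condition} if $\sum_{j}2^{-j}\ln\ln W_{j}<\infty$.
\end{definition}

If $\lambda=(\theta,1-\theta)$ and $q_{n}$ are the denominators of the convergents of $\theta$, these conditions are equivalent to the convergence of $\sum q_{n}^{-1}\ln q_{n+1}$ and of $\sum q_{n}^{-1}\ln\ln q_{n+1}$, respectively.

\subsection{Subshifts and aperiodic order}

A \emph{subshift} is a non-empty closed set $X$ of one-sided sequences over a finite alphabet with $S(X)=X$, where $S$ is the left-shift. Its \emph{language} $\mathcal{L}(X)$ consists of the factors of its elements, and $[w]$ is the set of elements of $X$ with prefix $w$. We write $|w|$ for the length of a word and $u|_{n}$ for the prefix of $u$ of length $n$. Prefixes may be empty. For a word or subshift $Y$, the number of its factors of length $n$ is $p_{Y}(n)$. We say that $Y$ has \emph{linear complexity} if $p_{Y}(n)=O(n)$. For minimal $X$, the \emph{repetitive function} $R(n)$ is the least length for which every word of that length in $\mathcal{L}(X)$ contains every word of length $n$ in $\mathcal{L}(X)$.

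For a word $w$ over $\{1,\dots,k\}$, the vector $\ab(w)\in\Z^{k}$ counts the occurrences of each letter. A subshift $X$ over this alphabet is \emph{balanced of slope $\lambda$} if $\|\ab(w)-|w|\lambda\|$ is bounded on $\mathcal{L}(X)$. A \emph{substitution} $\sigma$ sends letters to non-empty words and is extended by concatenation. Its \emph{matrix} $M$ has the columns $\ab(\sigma(i))$, so that $\ab(\sigma(w))=M\ab(w)$.

\subsection{Natural codings}

Factor maps are always continuous, and compact groups carry their normalised Haar measure.

\begin{definition}\label{def:coding}
A minimal subshift $X$ over $\{1,\dots,k\}$ is a \emph{natural coding} of $T_{\lambda}$ if there is a continuous map $\psi\colon X\to E$ with
\begin{equation}\label{eq:psi}
\psi(Sy)=\psi(y)+\lambda-e_{y_{1}}\qquad\text{for all } y=(y_{1},y_{2},\dots)\in X,
\end{equation}
such that almost every point of $\T$ has exactly one preimage under the factor map $f\coloneqq\psi\bmod\Gamma$.
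\end{definition}

The next proposition, proved in Section~\ref{sec:proof-main}, recovers the usual geometric picture. The set $\psi(X)$ is a fundamental domain on which $T_{\lambda}$ acts by exchanging $k$ pieces, and $X$ records the itineraries.

\begin{proposition}\label{prop:geometry}
Let $X$ be a natural coding of $T_{\lambda}$ and set $F_{w}\coloneqq\psi([w])$. For each $n$, the compact sets $F_{w}+\gamma$, with $w\in\mathcal{L}(X)$, $|w|=n$ and $\gamma\in\Gamma$, cover $E$ and have disjoint interiors. Each is the closure of its interior and has a null boundary, and their diameters tend to zero with $n$. Further, $F_{i}+\lambda-e_{i}\subseteq\psi(X)$ for each letter $i$. For almost every $x\in\T$, with preimage $y$, we have $T_{\lambda}^{n}x\in f([w])$ if and only if $S^{n}y\in[w]$, for all $n\geq0$ and all $w$.
\end{proposition}

A set $F\subseteq\T$ of measure $\nu$ is a \emph{bounded remainder set} if $\#\{0\leq j<n\colon T_{\lambda}^{j}x\in F\}-n\nu$ is bounded, uniformly for all $n$ and almost all $x$.

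\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:main}
For every $k=d+1\geq2$ there is a constant $C$ with the following property. For every $\lambda\in\Delta_{k}$, the translation $T_{\lambda}$ has a natural coding $X$ such that
\begin{enumerate}[leftmargin=2.5em]
\item $p_{X}(n)\leq Cn$ for all $n\geq1$,
\item $\|\ab(w)-|w|\lambda\|\leq 2d$ for all $w\in\mathcal{L}(X)$, and
\item $f([w])$ is a bounded remainder set for all $w\in\mathcal{L}(X)$.
\end{enumerate}
\end{theorem}

It follows that windows giving linear complexity can be found arbitrarily close to any prescribed window.

\begin{corollary}\label{cor:window}
Let $\lambda\in\Delta_{k}$, and let $F'\subseteq F''\subseteq\T$ with $F'$ compact and $F''$ open. There is a compact set $F$ with null boundary and $F'\subseteq F\subseteq F''$ such that, for almost every $x$, the sequence $(\mathbf{1}_{F}(T_{\lambda}^{n}x))_{n\geq0}$ has linear complexity.
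\end{corollary}

The next theorem treats general group rotations. We omit infinite groups of dimension zero, that is odometers, which are well known to be coded by Toeplitz subshifts of linear complexity.

\begin{theorem}\label{thm:groups}
For a minimal rotation of a compact metrisable abelian group $G$ of positive dimension, the following are equivalent.
\begin{enumerate}[leftmargin=2.5em]
\item The group $G$ is finite-dimensional.
\item The rotation is a factor of a minimal subshift of linear complexity.
\item The rotation is such a factor under a map for which almost every point has exactly one preimage.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:brjuno}
For $\lambda\in\Delta_{k}$ and $\alpha\geq1$, the following are equivalent.
\begin{enumerate}[leftmargin=2.5em]
\item There is a minimal subshift which is balanced of slope $\lambda$ and satisfies $R(n)=O(n^{\alpha})$.
\item The translation $T_{\lambda}$ is a factor of a minimal subshift, over some finite alphabet, with $R(n)=O(n^{\alpha})$.
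\item The slope $\lambda$ satisfies the Brjuno condition (if $\alpha=1$) or the P\'erez-Marco condition (if $\alpha>1$).
\end{enumerate}
\end{theorem}

\begin{remark}
For irrational $\theta$, it follows that $\mathrm{e}^{2\pi\mathrm{i}\theta}$ is a continuous eigenvalue of some linearly repetitive subshift exactly when $\theta$ is a Brjuno number. The slopes in the level sets $\Theta_{\alpha}$ of \cite{GKMSS} satisfy $q_{n+1}=O(q_{n}^{\alpha})$, and so are Brjuno numbers. Thus the Jarn\'{\i}k hierarchy belongs to the Sturmian coding. For the rotation itself, all exponents $\alpha>1$ impose one and the same condition.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Classical tools}

Besides Dirichlet's approximation theorem, we use the following results.

\begin{theorem}[Gottschalk and Hedlund, see {\cite[Section 2.9]{KH}}]\label{thm:GH}
If a continuous function $g\colon X\to E$ on a minimal subshift has uniformly bounded Birkhoff sums, then $g=\psi\circ S-\psi$ for a continuous $\psi\colon X\to E$.
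\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1]{BSTY}}]\label{thm:rec}
If the matrix of a substitution $\sigma$ has non-zero determinant, then a non-periodic two-sided sequence can be cut into blocks $\sigma(i)$ in at most one way.
\end{theorem}

\begin{theorem}[Mahler, see {\cite[Chapters V and VIII]{Cas}}]\label{thm:mahler}
If the dual of a norm on $\R^{k}$ is at least $1$ on $\Z^{k}\setminus\{0\}$, then $\Z^{k}$ has a basis of vectors of norm at most $k\cdot k!$.
\end{theorem}

\begin{theorem}[Steinitz, see \cite{GS}]\label{thm:steinitz}
In a normed space of dimension at most $k$, finitely many vectors of norm at most $1$ with sum zero can be ordered so that all partial sums have norm at most $k$.
\end{theorem}

Only the first of these is needed for Theorem~\ref{thm:main}.

\subsection{Lattice bases}

Let $\lambda\in\R^{k}$ be independent and let $\iota$ be the index with $|\lambda_{\iota}|=\|\lambda\|$. Define
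\[
\tau_{\lambda}(x)\coloneqq x_{\iota}/\lambda_{\iota},\qquad
\pi_{\lambda}x\coloneqq x-\tau_{\lambda}(x)\lambda,\qquad
D_{\lambda}(x)\coloneqq\min_{t\in\R}\|x-t\lambda\|.
\]
The function $D_{\lambda}$ is a seminorm, and $D_{\lambda}(x)\leq\|\pi_{\lambda}x\|\leq2D_{\lambda}(x)$. We drop the subscript when it is clear.

The next lemma proceeds by factoring out one good approximation. A recursion of this kind underlies the algorithm of Ferguson and Forcade \cite{FF}. We need, in addition, positivity and a lower bound for the coefficients in terms of linear forms of bounded height.

\begin{lemma}\label{lem:basis}
For $k\geq1$ and $\delta>0$ there is an $L$ such that, for every independent $\lambda\in\R^{k}$, the lattice $\Z^{k}$ has a basis $v_{1},\dots,v_{k}$ with
\[
\tau(v_{i})>0,\qquad\|\pi v_{i}\|\leq\delta,\qquad\text{and}\qquad
\lambda=\sum_{i}\mu_{i}v_{i}\quad\text{where}\quad\mu_{i}\geq2^{-k}\omega_{\lambda}(L).
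\]
\end{lemma}

\begin{proof}
For $k=1$ take $v_{1}=\operatorname{sign}\lambda$ and $L=1$. Let $k\geq2$. The assertion is unchanged by scaling $\lambda$ and by signed permutations of the coordinates. So assume that $\lambda_{k}=\|\lambda\|=1$, whence $\tau(x)=x_{k}$. Fix an integer $N\geq\max\{2,3/\delta\}$, and put $Q\coloneqq N^{k-1}$ and $\epsilon\coloneqq\min\{\delta/4,1/(9Q)\}$.

Let $v$ minimise $\|\pi v\|$ among the integer vectors with $1\leq\tau(v)\leq Q$. By independence and Dirichl't's theorem, $0<\|\pi v\|\leq1/N$. Hence $v$ is primitive, $\|v\|\leq Q+1$, and
\begin{equation}\label{eq:best}
\|\pi z\|\geq\|\pi v\|\quad\text{for all } z\in\Z^{k}\setminus\{0\}\text{ with }|\tau(z)|\leq Q.
\end{equation}
For each of the finitely many possible $v$, fix $A\in\mathrm{GL}_{k}(\Z)$ with $Ae_{k}=v$. Let $a=a(k,\delta)\geq1$ bound the operator norms of these matrices and of their inverse transposes.

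Write $A^{-1}\lambda=(\bar\lambda,\lambda^{*})\in\R^{k-1}\times\R$. Apply the inductive hypothesis to $\bar\lambda$ with accuracy $\epsilon/a$. This gives a constant $L'$, a basis $\bar u_{1},\dots,\bar u_{k-1}$ of $\Z^{k-1}$, and coefficients
\[
\mu_{j}\geq2^{1-k}\omega_{\bar\lambda}(L')\geq2^{1-k}\omega_{\lambda}(L),\qquad\text{where } L\coloneqq aL'.
\]
The numbers $t_{j}\coloneqq\tau_{\bar\lambda}(\bar u_{j})$ are positive, and $\sum_{j}\mu_{j}t_{j}=1$. Choose $s_{j}\in[-1/2,1/2]$ with $t_{j}\lambda^{*}-s_{j}\in\Z$, and set
\[
u_{j}\coloneqq A(\bar u_{j},t_{j}\lambda^{*}-s_{j})=t_{j}\lambda+\xi_{j}-s_{j}v,
\qquad\text{where}\quad\xi_{j}\coloneqq A(\bar u_{j}-t_{j}\bar\lambda,0).
\]
Then $\|\xi_{j}\|\leq\epsilon$, and so $\|\pi u_{j}\|\leq2\epsilon+\|\pi v\|/2$.

The vectors $v_{j}\coloneqq u_{j}-v$, for $j<k$, and $v_{k}\coloneqq v$ form a basis of $\Z^{k}$. They satisfy $\|\pi v_{i}\|\leq2\epsilon+3/(2N)\leq\delta$. Moreover,
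\[
\lambda-\sum_{j<k}\mu_{j}v_{j}=\mu_{k}v_{k}\qquad\text{with}\quad
\mu_{k}\coloneqq\sum_{j<k}\mu_{j}(1+s_{j})\geq\mu_{1}/2.
\]

It remains to show that $\tau(u_{j})>\tau(v)$. We have $\tau(u_{j})\geq-\epsilon-\tau(v)/2\geq-\tau(v)$. If $\tau(u_{j})\leq\tau(v)$, then \eqref{eq:best} applies to $u_{j}$, and it shows that $\|\pi v\|$ and $\|\pi u_{j}\|$ are both at most $4\epsilon$. The integer vector
\[
\tau(v)u_{j}-\tau(u_{j})v=\tau(v)\pi u_{j}-\tau(u_{j})\pi v
\]
then has norm at most $8Q\epsilon<1$, and so vanishes. This contradicts the linear independence of $u_{j}$ and $v$.
\end{proof}

One step of Jacobi--Perron type makes the vector with the largest coefficient also the longest.

\begin{lemma}\label{lem:JP}
Let $k\geq2$ and $\delta\in(0,1)$, let $\lambda\in\R^{k}$ be positive and independent, and let $\Lambda\subseteq\Z^{k}$ be a subgroup of finite index. Then $\Lambda$ has a basis $v_{1},\dots,v_{k}$ with non-negative entries such that
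\begin{enumerate}[leftmargin=2.5em]
\item $\tau(v_{i})>0$ and $\|\pi v_{i}\|\leq\delta$ for all $i$,
\item $v_{k}$ is positive and $v_{k}\geq v_{i}$ entrywise for all $i$, and
\item $\lambda=\sum_{i}\mu_{i}v_{i}$ with $0<\mu_{i}\leq\mu_{k}$.
\end{enumerate}
If $\Lambda=\Z^{k}$, we may also require that $\tau(v_{k})\leq2^{k}/\omega_{\lambda}(L)$, where $L$ depends only on $k$ and $\delta$.
\end{lemma}

\begin{proof}
Write $\Lambda=A\Z^{k}$, with $A$ the identity if $\Lambda=\Z^{k}$. Apply Lemma~\ref{lem:basis} to $A^{-1}\lambda$ with accuracy $\delta/(2k\|A\|)$, and map the result by $A$. We obtain a basis $v_{i}'$ of $\Lambda$ with $\lambda=\sum\mu_{i}'v_{i}'$ and $\mu_{i}'>0$, where each $v_{i}'$ lies within $\delta/(2k)$ of a positive multiple of $\lambda$. The entries of $v_{i}'$ are integers greater than $-1$, and $\|\pi v_{i}'\|\leq\delta/k<1$. As $v_{i}'\neq0$, it follows that $\tau(v_{i}')>0$.

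Renumber so that $\mu_{k}'$ is the smallest coefficient. For $i<k$ put $a_{i}\coloneqq\lfloor\mu_{i}'/\mu_{k}'\rfloor\geq1$ and $v_{i}\coloneqq v_{i}'$, and let $v_{k}\coloneqq v_{k}'+\sum_{i<k}a_{i}v_{i}'$. This gives (2). The new coefficients are $\mu_{k}=\mu_{k}'$ and $\mu_{i}=\mu_{i}'-a_{i}\mu_{k}'$. They are non-zero by independence, which gives (3). From $\sum\mu_{i}\pi v_{i}=0$ we get $\|\pi v_{k}\|\leq\sum_{i<k}\|\pi v_{i}\|\leq\delta$. Finally, $\sum\mu_{i}\tau(v_{i})=1$ yields $\tau(v_{k})\leq1/\mu_{k}'$, and with it the last assertion.
\end{proof}

\subsection{Adapted substitutions}

\begin{definition}\label{def:adapted}
Let $\lambda\in\R^{k}$ be positive and independent. A substitution $\sigma$ on $\{1,\dots,k\}$ with matrix $M$ is \emph{$K$-adapted to $\lambda$} if the following hold.
\begin{enumerate}[label=(A\arabic*),leftmargin=3em]
\item We have $\det M\neq0$, the vector $\mu\coloneqq M^{-1}\lambda$ is positive, and $\mu_{k}=\|\mu\|$.
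\item Every $\sigma(i)$ is a prefix of $\sigma(k)$, and $\sigma(k)$ contains every letter.
\item $D_{\lambda}(Mx)\leq D_{\mu}(x)/100$ for all $x\in\R^{k}$.
\item $D_{\lambda}(\ab(w))\leq0.52$ for every prefix $w$ of $\sigma(k)$.
\item For all $i$ and all $t\in[0,\tau_{\lambda}(Me_{i})]$, some prefix $w$ of $\sigma(i)$ satisfies $\|\ab(w)-t\lambda\|\leq0.52$.
\item $p_{\sigma(k)}(n)\leq Kn$ for all $n\geq1$.
\end{enumerate}
\end{definition}

The \emph{increment word} of a finite sequence of vectors $z(0),\dots,z(n_{0})$ is the word whose letters are the differences $z(n+1)-z(n)$. The induction on the dimension passes through the following statement, which is trivial for $r=0$.

\medskip
\noindent$\mathrm{P}(r)$: \emph{There is an $A\in\N$ such that, for all $\beta\in\R^{r}$ and $n_{0}\in\N$, there are $z(0),\dots,z(n_{0})\in\Z^{r}$ with $\|z(n)-n\beta\|\leq A$ whose increment word has at most $An$ factors of length $n$, for every $n\geq1$.}
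\medskip

\begin{proposition}\label{prop:step}
Let $k\geq2$.
\begin{enumerate}[leftmargin=2.5em]
\item If $\mathrm{P}(k-2)$ holds, there is a $K$ such that every positive independent $\lambda\in\R^{k}$ has a $K$-adapted substitution with $M\in\mathrm{GL}_{k}(\Z)$.
\item If $\mathrm{P}(k-1)$ holds, there is a $K$ such that, for every such $\lambda$ and every subgroup $\Lambda\subseteq\Z^{k}$ of finite index, there is a $K$-adapted substitution with $M\Z^{k}=\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Scale $\lambda$ so that its largest entry is $\lambda_{\iota}=1$. Take $v_{1},\dots,v_{k}$ from Lemma~\ref{lem:JP} with $\delta=1/(100k)$, and with $\Lambda=\Z^{k}$ in case (1). The numbers $\tau(v_{i})$ are positive integers. Set $\beta\coloneqq\lambda/100$ and $n_{0}\coloneqq100\,\tau(v_{k})$.

\smallskip
\emph{Step 1: following the line on a fine grid.} We construct $g(0),\dots,g(n_{0})\in q^{-1}\Z^{k}$ with
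\begin{equation}\label{eq:g}
\|g(n)-n\beta\|\leq0.01\quad\text{and}\quad g_{\iota}(n)=n/100,
\end{equation}
whose increment word has at most $K_{1}n$ factors of length $n$. Here $q\in\N$ and $K_{1}$ are bounded in terms of $k$ alone.

In case (2) put $q\coloneqq100A$, apply $\mathrm{P}(k-1)$ to $(q\beta_{j})_{j\neq\iota}$, and divide by $q$.

In case (1), choose $\ell\in\Z^{k}$ which attains $\omega_{\lambda}(L)$. Then $0<\|\ell\|\leq L$ and $n_{0}|\ell\cdot\beta|\leq2^{k}$. Since $\omega_{\lambda}(L)<1$, the vector $\ell$ is not a multiple of $e_{\iota}$, and so $\ell_{\kappa}\neq0$ for some $\kappa\neq\iota$. Put $N\coloneqq100\lceil kLA+1\rceil$. Apply $\mathrm{P}(k-2)$ to $(N\beta_{j})_{j\neq\iota,\kappa}$ to obtain integers $z_{j}(n)$, and let $z_{\iota}(n)\coloneqq nN/100$. Define $s(n)\coloneqq\lfloor nN\,\ell\cdot\beta\rfloor$ and
\[
g_{j}(n)\coloneqq\frac{z_{j}(n)}{N}\quad(j\neq\kappa),\qquad
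g_{\kappa}(n)\coloneqq\frac{1}{N\ell_{\kappa}}\Big(s(n)-\sum_{j\neq\kappa}\ell_{j}z_{j}(n)\Big).
\]
Each coordinate differs from that of $n\beta$ by at most $(kLA+1)/N$. So \eqref{eq:g} holds, and we may take $q=N|\ell_{\kappa}|$. The sequence $s$ is monotone with $s(0)=0$ and $|s(n_{0})|\leq2^{k}N+1$. Hence it changes at no more than $2^{k}N+1$ steps. At most $(2^{k}N+1)n$ runs of $n$ consecutive steps contain such a change. On every other run, the increments of $g$ are determined by those of $z$. Thus $K_{1}=A+2^{k}N+1$ will do.

\smallskip
\emph{Step 2: rounding to a monotone path.} Define $b(n)\in\Z^{k}$ by
\[
b_{j}(n)\coloneqq\max_{0\leq m\leq n}\lfloor g_{j}(m)+1/2\rfloor.
\]
As $\beta$ is positive, \eqref{eq:g} gives $\|b(n)-n\beta\|\leq0.51$. Consequently $b(0)=0$, all increments of $b$ lie in $\{0,1\}^{k}$, and $b(100\,\tau(v_{i}))=v_{i}$. At each step write down, in increasing order, the indices of the coordinates of $b$ which increase. Let $\sigma(i)$ be the word produced by the first $100\,\tau(v_{i})$ steps.

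Then $Me_{i}=v_{i}$, and (A1) and (A2) follow from Lemma~\ref{lem:JP}. If $x=t\mu+\xi$, then $Mx=t\lambda+\sum\xi_{i}v_{i}$. So $D_{\lambda}(Mx)\leq k\delta\|\xi\|$, which is (A3). If $w$ is a prefix of $\sigma(k)$, then for some $n$ each entry of $\ab(w)$ equals the corresponding entry of $b(n)$ or of $b(n+1)$. This gives (A4). For (A5) take the prefix produced by the first $\lfloor100t\rfloor$ steps.

\smallskip
\emph{Step 3: complexity.} The state $c(n)\coloneqq g(n)-b(n)$ lies in $q^{-1}\Z^{k}\cap[-1,1]^{k}$, and
\[
b_{j}(n+1)-b_{j}(n)=\max\{0,\lfloor c_{j}(n)+g_{j}(n+1)-g_{j}(n)+1/2\rfloor\}.
\]
Thus a run of increments of $b$ is determined by the initial state and the corresponding run of increments of $g$. The increment word of $b$ therefore has at most $K_{2}n$ factors of length $n$, where $K_{2}\coloneqq(2q+1)^{k}K_{1}$. Any $100$ consecutive steps produce the letter $\iota$. So a factor of $\sigma(k)$ of length $n$ is determined by the position of its first letter within the output of a step, together with the $100n+1$ increments from that step onwards (or all remaining increments, if there are fewer). Hence $p_{\sigma(k)}(n)\leq k(K_{2}+1)(100n+1)$, which gives (A6).
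\end{proof}

\subsection{Limit words}\label{sec:limit}

Throughout this subsection let $\lambda^{(0)}=\lambda\in\Delta_{k}$. For $m\geq0$, let $\sigma_{m}$ be $K$-adapted to $\lambda^{(m)}$, with matrix $M_{m}$, and let $\lambda^{(m+1)}\coloneqq M_{m}^{-1}\lambda^{(m)}$. This vector is again positive and independent. Write
\[
D_{m}\coloneqq D_{\lambda^{(m)}},\qquad
\sigma_{m,n}\coloneqq\sigma_{m}\circ\dots\circ\sigma_{n-1},\qquad
B_{m}\coloneqq M_{0}\cdots M_{m-1},\qquad
H_{m}\coloneqq|\sigma_{0,m}(k)|.
\]
By (A2), $H_{m}=\max_{i}|\sigma_{0,m}(i)|$ and $1=H_{0}<H_{1}<\cdots$. We have $\sum_{i}\lambda^{(m)}_{i}|\sigma_{0,m}(i)|=h(B_{m}\lambda^{(m)})=1$. With (A1) this gives
\begin{equation}\label{eq:freq}
\|\lambda^{(m)}\|\leq1/H_{m}\qquad\text{for all } m\geq0.
\end{equation}

\begin{lemma}\label{lem:limit}
For each $m$, the words $\sigma_{m,n}(k)$ converge to an infinite word $u^{(m)}$, and $u^{(m)}=\sigma_{m}(u^{(m+1)})$. We have $D_{m}(\ab(w))\leq1$ for prefixes $w$ of $u^{(m)}$, and $D_{m}(\ab(w))\leq2$ for factors. The orbit closure $X$ of $u\coloneqq u^{(0)}$ is minimal. For each $w\in\mathcal{L}(X)$ there is a $\nu_{w}$ such that every word of length $n$ in $\mathcal{L}(X)$ contains $n\nu_{w}+O(1)$ occurrences of $w$.
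\end{lemma}

\begin{proof}
For $n>m$, a prefix of $\sigma_{m,n}(i)$ has the form $\sigma_{m}(w')w''$, where $w'$ is a prefix of $\sigma_{m+1,n}(i)$ and $w''$ is a prefix of $\sigma_{m}(k)$. By (A3), (A4) and induction on $n-m$, every prefix $w$ of $\sigma_{m,n}(i)$ satisfies $D_{m}(\ab(w))\leq1$.

By (A3), $D_{m}(\ab(\sigma_{m,n}(i)))\leq100^{m-n}$. The line $\R\lambda^{(m)}$ has a positive direction and contains no non-zero integer point. Hence all entries of $\ab(\sigma_{m,n}(i))$ tend to infinity with $n$. For $n'>n>m$, the word $\sigma_{m,n'}(k)$ begins with some $\sigma_{m,n}(i)$, which is a prefix of $\sigma_{m,n}(k)$. So the limits exist, and the stated identity and bounds follow. Each prefix of $u$ lies in some $\sigma_{0,m}(k)$, and hence in all $\sigma_{0,n}(i)$ for large $n$. It therefore recurs with bounded gaps, and $X$ is minimal.

Given $w$, choose $m\geq1$ so that all $\sigma_{0,m}(i)$ have length at least $|w|$. They then share their first $|w|$ letters. So the number of occurrences of $w$ in $u=\sigma_{0,m}(u^{(m)})$ which start in a block $\sigma_{0,m}(i)$ depends only on $i$. Call it $N_{i}$. For a factor $w'$ of $u^{(m)}$ we have $\ab(w')=t\lambda^{(m)}+O(1)$ for some $t$. The word $\sigma_{0,m}(w')$ then has length $t+O(1)$, and $t\sum_{i}N_{i}\lambda_{i}^{(m)}+O(1)$ occurrences start in it. This proves the last assertion.
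\end{proof}

\begin{lemma}\label{lem:complexity}
We have $p_{X}(n)\leq Cn$ for all $n\geq1$, where $C$ depends only on $k$ and $K$.
\end{lemma}

\begin{proof}
Let $w$ be a factor of $u^{(m)}$, and write $\ab(w)=t\lambda^{(m)}+\xi$ with $\|\xi\|\leq2$. Applying $h\circ B_{m}$ gives $|t|\leq|\sigma_{0,m}(w)|+2kH_{m}$. By \eqref{eq:freq}, $|w|\leq k|t|/H_{m}+2k$. With $c\coloneqq6k^{2}$ we conclude, for all $x\geq1$, that
\begin{equation}\label{eq:short}
|\sigma_{0,m}(w)|\leq3xH_{m}\quad\text{implies}\quad|w|\leq cx.
\end{equation}

Choose $m$ with $H_{m}\leq n<H_{m+1}$, and let $r\coloneqq\lceil cn/H_{m}\rceil$. Consider an occurrence in $u$ of a word of length $n$. The blocks of level $m+1$ which it meets form a word $\sigma_{0,m+1}(w')$ of length at most $3H_{m+1}$. The blocks of level $m$ which it meets form a word $\sigma_{0,m}(w)$ of length at most $3n$, where $w$ is a factor of $\sigma_{m}(w')$. By \eqref{eq:short}, $|w'|\leq c$ and $|w|\leq r$.

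Our word is therefore determined by two data. The first is its starting position in its first block of level $m$, for which there are at most $H_{m}$ choices. The second is the run of $r$ letters of $\sigma_{m}(w')$ which starts where $w$ starts, truncated at the end of $\sigma_{m}(w')$ if necessary. There are at most $k^{c+1}$ choices of $w'$. For each, the run is either a factor of $\sigma_{m}(k)$ of length $r$, or starts among the last $r$ letters of one of the at most $c$ blocks of $\sigma_{m}(w')$. By (A6),
\[
p_{X}(n)\leq H_{m}\,k^{c+1}(K+c)\,r\leq2c\,k^{c+1}(K+c)\,n.\qedhere
\]
\end{proof}

Let $\Lambda_{m}\coloneqq B_{m}\Z^{k}$ and $\T_{m}\coloneqq\{x\in\R^{k}/\Lambda_{m}\colon h(x)\in\Z\}$, and let $\T_{\infty}$ be the inverse limit of these compact groups. If all $M_{m}$ are unimodular, then $\T_{\infty}=\T$. By independence, a vector $\ell\in\Q^{k}$ with $\ell\cdot\lambda\in\Z$ is an integer multiple of $(1,\dots,1)$. Hence the rotation by $\lambda$ is minimal and ergodic on each $\T_{m}$, and so on $\T_{\infty}$.

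\begin{lemma}\label{lem:injective}
If $f\colon X\to\T_{\infty}$ is continuous and $f(S^{n}u)=n\lambda$ for all $n\geq0$, then almost every point has exactly one preimage under $f$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:capture}
\text{if } z\in\Z^{k},\ t\geq0\text{ and }\|z-t\lambda^{(m)}\|\leq0.4,\text{ then } z=\ab(w)\text{ for a prefix } w\text{ of } u^{(m)}.
\end{equation}
Let $\tau=\tau_{\lambda^{(m)}}$ and $x_{j}\coloneqq M_{m}\ab(u^{(m+1)}|_{j})$. By (A3) and Lemma~\ref{lem:limit}, $D_{m}(x_{j})\leq0.01$, and so $\|x_{j}-\tau(x_{j})\lambda^{(m)}\|\leq0.02$. The numbers $\tau(x_{j})$ increase from $0$ to infinity. Choose $j$ with $\tau(x_{j})\leq t\leq\tau(x_{j+1})$, and apply (A5) to $t-\tau(x_{j})$ and the $(j+1)$-th letter of $u^{(m+1)}$. This gives a prefix $w$ of $u^{(m)}$ with $\|\ab(w)-t\lambda^{(m)}\|\leq0.54$. The integer vectors $z$ and $\ab(w)$ are at distance less than one, which proves \eqref{eq:capture}.

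Put $\rho\coloneqq1/(10k)$, and let $m$ be so large that $H_{m}\geq20k$. The open set
\[
O_{m}(\rho)\coloneqq\{B_{m}(e_{k}/2+\xi)\colon\|\xi\|<\rho\}
\]
embeds in $\R^{k}/\Lambda_{m}$. Let $U_{m}$ be the intersection of its image with $\T_{m}$. For $x\in U_{m}$, let $j(x)$ be the value of $h$ at the representative of $x$ in $O_{m}(\rho)$. The function $j$ is integer-valued and locally constant, and $|j(x)-H_{m}/2|\leq H_{m}/10$.

The set $U_{m}$ has measure at least $\rho^{k}$. Indeed, consider the map $x\mapsto x-\{h(x)\}\lambda$ from $\R^{k}/\Lambda_{m}$ to $\T_{m}$, where the braces denote the fractional part. It commutes with translations by $\T_{m}$, and so carries Haar measure to Haar measure. By \eqref{eq:freq} it maps the image of $O_{m}(\rho/2)$, which has measure $\rho^{k}$, into $U_{m}$.

Suppose that $n\geq1/\lambda^{(m)}_{k}$ and $n\lambda\in U_{m}$. Then $n\lambda^{(m)}=z+e_{k}/2+\xi$ with $z\in\Z^{k}$ and $\|\xi\|<\rho$. By (A1), the vector $a\coloneqq\lambda^{(m)}/(4\lambda^{(m)}_{k})$ has last entry $1/4$ and all other entries in $(0,1/4]$. Hence
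\[
\|n\lambda^{(m)}-a-z\|\leq1/4+\rho\qquad\text{and}\qquad\|n\lambda^{(m)}+a-(z+e_{k})\|\leq1/4+\rho.
\]
By \eqref{eq:capture}, $u^{(m)}$ has a prefix $w$ with $\ab(w)=z$, and this prefix is followed by the letter $k$. Further, $|\sigma_{0,m}(w)|=h(B_{m}z)=n-j(n\lambda)$. So $S^{n}u$ begins with the word obtained from $\sigma_{0,m}(k)$ by deleting its first $j(n\lambda)$ letters.

By minimality, every $y\in X$ is a limit of points $S^{n}u$ with $n\to\infty$. Consequently, if $x\in\T_{\infty}$ projects into $U_{m}$, then all elements of $f^{-1}(x)$ share a prefix of length at least $0.4H_{m}$. The points which project into infinitely many $U_{m}$ form a set of measure at least $\rho^{k}$. As $f$ is onto, each of them has exactly one preimage. Finally, $f^{-1}(x+\lambda)=S(f^{-1}(x))$, since $S$ is surjective. So the set of points with one preimage is forward invariant, and by ergodicity it has full measure.
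\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proofs of Proposition~\ref{prop:geometry}, Theorem~\ref{thm:main} and Corollary~\ref{cor:window}}\label{sec:proof-main}

\begin{proof}[Proof of Proposition~\ref{prop:geometry}]
Let $Z\subseteq\T$ be the set of points with one preimage. It has full measure and, as above, is forward invariant. This gives the statement on itineraries. Since $f$ is onto, the sets $F_{w}+\gamma$ form a locally finite closed cover of $E$. A point lying over $Z$ belongs to exactly one of them, and hence to its interior. Thus boundaries and overlaps are null, and the interiors are disjoint. By minimality $f^{-1}(Z)$ is dense in $X$, so $F_{w}$ is the closure of its interior. The remaining claims follow from \eqref{eq:psi} and the uniform continuity of $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first observe that the theorem for $r+1\geq2$ letters implies $\mathrm{P}(r)$. Given $\beta$ and $n_{0}$, move $\beta$ by less than $1/n_{0}$ so that $(1,\beta_{1},\dots,\beta_{r})$ is independent. Let $\lambda\in\Delta_{r+1}$ be the slope with $\lambda_{j}=\{\beta_{j}\}/r$ for $j\leq r$, and let $y$ belong to the subshift given by the theorem. Put
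\[
z_{j}(n)\coloneqq n\lfloor\beta_{j}\rfloor+r\ab(y|_{n})_{j}.
\]
For $n\leq n_{0}$, the vector $z(n)$ lies within $2r^{2}+1$ of $n$ times the original $\beta$. Its increment word is a letter-by-letter image of a prefix of $y$. This proves $\mathrm{P}(r)$.

Now argue by induction on $k$. The statement $\mathrm{P}(k-2)$ holds, trivially if $k=2$, and by the inductive hypothesis otherwise. Given $\lambda\in\Delta_{k}$, repeated use of Proposition~\ref{prop:step}(1) yields substitutions as in Section~\ref{sec:limit}, with unimodular matrices and with $K$ depending only on $k$. Let $u$ and $X$ be as in Lemma~\ref{lem:limit}. Part (1) is Lemma~\ref{lem:complexity}.

For $w\in\mathcal{L}(X)$, write $\ab(w)=t\lambda+\xi$ with $\|\xi\|\leq2$. Then $\ab(w)-|w|\lambda=\xi-h(\xi)\lambda$. The $i$-th entry of this vector has modulus at most $2(1-\lambda_{i})+2d\lambda_{i}\leq2d$, which gives part (2).

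Theorem~\ref{thm:GH} now provides a continuous $\psi$ satisfying \eqref{eq:psi}, and we normalise it by $\psi(u)=0$. Then $f(S^{n}u)=n\lambda$ in $\T$, and Lemma~\ref{lem:injective} shows that $X$ is a natural coding. By Proposition~\ref{prop:geometry} and Lemma~\ref{lem:limit}, almost every orbit visits $f([w])$ exactly $n\nu_{w}+O(1)$ times in $n$ steps, with a uniform error. By the ergodic theorem $\nu_{w}$ is the measure of $f([w])$. This gives part (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:window}]
Let $X$ be as in Theorem~\ref{thm:main}. For large $N$, each set $f([w])$ with $|w|=N$ which meets $F'$ lies in $F''$. Let $F$ be the union of these sets. By Proposition~\ref{prop:geometry}, $F$ has null boundary. For almost every $x$, the sequence in question is the image of an element of $X$ under a sliding block code of width $N$. It therefore has at most $C(n+N)$ factors of length $n$.
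\end{proof}

\subsection{Proof of Theorem~\ref{thm:groups}}

\begin{proof}
Let $A\subseteq\R$ be the group of all $\theta$ for which $\mathrm{e}^{2\pi\mathrm{i}\theta}$ is an eigenvalue of the rotation. By Pontryagin duality, $A/\Z$ is the dual group of $G$, it determines the rotation, and $A$ has rank $\dim G+1$. Clearly (3) implies (2).

\smallskip
(2) $\Rightarrow$ (1): This is a standard argument; compare \cite{Tij}. Let $\nu$ be an invariant probability measure on the subshift $X$, and let $V_{n}\subseteq\R$ be the $\Q$-span of the measures of the cylinders of length $n+1$. These measures form a circulation on the connected graph whose vertices and edges are the words of lengths $n$ and $n+1$. Hence $\dim_{\Q}V_{n}\leq p_{X}(n+1)-p_{X}(n)+1$. The right-hand side is bounded along a subsequence and the spaces $V_{n}$ increase. So their union $V$ is finite-dimensional.

For $\theta\in A$, write a corresponding eigenfunction on the totally disconnected space $X$ as $\mathrm{e}^{2\pi\mathrm{i}\phi}$, with $\phi$ real and continuous. The function $\theta+\phi-\phi\circ S$ is continuous and integer-valued, and its integral is $\theta$. Thus $A\subseteq V$.

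\smallskip
(1) $\Rightarrow$ (3): Let $k\geq2$ be the rank of $A$. As in Section~\ref{sec:slopes}, there is a $\lambda\in\Delta_{k}$ with entries in $A$. The map $\ell\mapsto\ell\cdot\lambda$ identifies $A$ with the union of an increasing sequence of lattices $\Z^{k}=A_{0}\subseteq A_{1}\subseteq\dots\subseteq\Q^{k}$. Their dual lattices decrease and have finite index in $\Z^{k}$.

We have proved $\mathrm{P}(k-1)$. By Proposition~\ref{prop:step}(2), we may therefore choose the substitutions of Section~\ref{sec:limit} one after another so that $\Lambda_{m}=B_{m}\Z^{k}$ is the dual lattice of $A_{m}$. The given rotation is then the rotation by $\lambda$ on $\T_{\infty}$. By Lemmas~\ref{lem:limit}, \ref{lem:complexity} and \ref{lem:injective}, it remains to show, for each $m$, that $S^{n}u\mapsto n\lambda\bmod\Lambda_{m}$ extends continuously to $X$.

As before, Theorem~\ref{thm:GH} gives a continuous $\psi$ with $n\lambda=\psi(S^{n}u)+\ab(u|_{n})$. The letter frequencies are irrational, so no two-sided sequence with language in $\mathcal{L}(X)$ is periodic. Apply Theorem~\ref{thm:rec} to $\sigma_{0,m}$. By compactness there is an $N$ such that the first $2N+1$ letters of $S^{n}u$ determine both the block $\sigma_{0,m}(i)$ in which the middle letter lies and its position in that block. Whole blocks have their letter counts in $\Lambda_{m}$. So these $2N+1$ letters determine $\ab(u|_{n+N})$ modulo $\Lambda_{m}$, and hence also $\ab(u|_{n})$ modulo $\Lambda_{m}$. The latter thus extends to a locally constant function on $X$, as required.
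\end{proof}

\subsection{Proof of Theorem~\ref{thm:brjuno}}

The implication (1) $\Rightarrow$ (2) follows from Theorem~\ref{thm:GH}. We prove (2) $\Rightarrow$ (3) and (3) $\Rightarrow$ (1). The first argument uses iterated complete return words, as in \cite{KLS}. The repetitivity bound in the second follows the usual argument for proper primitive substitutions \cite{Dur}.

\begin{proof}[Proof of \textup{(2) $\Rightarrow$ (3)}]
Let $f\colon X\to\T$ be the factor map, and choose $c\geq2$ with $R(n)+1\leq cn^{\alpha}$ for all $n$. After composing $f$ with a translation, we find a non-empty word $w_{0}\in\mathcal{L}(X)$ such that $f$ lifts on $[w_{0}]$ to a map $\psi$ into $\R^{k}$ with $\|\psi\|\leq1/10$. Put $n_{0}\coloneqq|w_{0}|$ and $n_{m+1}\coloneqq cn_{m}^{\alpha}$. Let $L_{m}$ be the least norm of a non-zero $\ell\in\Z^{k}$ with $|\ell\cdot\lambda|\leq1/(2n_{m})$.

We construct words $w_{m}$ with $|w_{m}|\leq n_{m}$, each a prefix of the next. Given $w_{m}$, take $y\in[w_{m}]$, and let $0=t_{0}<t_{1}<\cdots$ be the times $t$ at which $S^{t}y\in[w_{m}]$. By the definition of $R$,
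\[
t_{i+1}-t_{i}+|w_{m}|\leq R(|w_{m}|)+1\leq n_{m+1}.
\]
Write
\[
\xi_{i}\coloneqq\psi(S^{t_{i+1}}y)-\psi(S^{t_{i}}y)=(t_{i+1}-t_{i})\lambda-z_{i}\qquad\text{with } z_{i}\in\Z^{k},
\]
and let $\ell$ attain $L_{m+1}$. If all $\ell\cdot z_{i}$ vanished, then $t_{i}\,\ell\cdot\lambda$ would be bounded, which is impossible. So for some $i$ we have $|\ell\cdot\xi_{i}|\geq1/2$. For this $i$, the moduli of the entries of $\xi_{i}$ add up to at least $1/(2L_{m+1})$. Let $g\coloneqq t_{i+1}-t_{i}$, and let $w_{m+1}$ be the prefix of $S^{t_{i}}y$ of length $g+|w_{m}|$.

For every $y'\in[w_{m+1}]$, both $y'$ and $S^{g}y'$ lie in $[w_{m}]$. The vectors $\psi(S^{g}y')-\psi(y')$ and $\xi_{i}$ are congruent modulo $\Z^{k}$ and have norm at most $1/5$, so they are equal. Hence $\psi([w_{m}])$ contains both $\psi([w_{m+1}])$ and its translate by $\xi_{i}$. Let $\varrho_{m}$ be the sum of the diameters of the coordinate projections of $\psi([w_{m}])$. We have shown that $\varrho_{m}\geq\varrho_{m+1}+1/(2L_{m+1})$, and therefore $\sum_{m}1/L_{m}<\infty$.

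Now $L_{m}\leq2^{j}$ if and only if $n_{m}\leq W_{j}/6$. Thus
\[
\sum_{j\geq0}2^{-j}\,\#\{m\colon n_{m}\leq W_{j}/6\}=\sum_{m}\ \sum_{j\colon2^{j}\geq L_{m}}2^{-j}\leq\sum_{m}\frac{2}{L_{m}}<\infty.
\]
If $\alpha=1$, then $\ln n_{m}=O(m)$, and the Brjuno condition follows. If $\alpha>1$, then $\ln\ln n_{m}=O(m)$, and the P\'erez-Marco condition follows.
\end{proof}

\begin{proof}[Proof of \textup{(3) $\Rightarrow$ (1)}]
Write $D=D_{\lambda}$. We build words in levels, which are grouped into phases. Each level of phase $j$ adds $O(2^{-j})$ to the distance from the line $\R\lambda$. During this phase, a basis of accuracy $2^{-j-1}$ is gradually assembled from one of accuracy $2^{-j}$.

\smallskip
\emph{Step 1: bases.} The unit ball of the norm $\max\{\|x\|/W_{j},2^{j}D(x)\}$ contains $W_{j}\lambda$ and all $2^{-j}e_{i}$. So the dual norm of $\ell\in\Z^{k}\setminus\{0\}$ is at least $\max\{W_{j}|\ell\cdot\lambda|,2^{-j}\|\ell\|\}\geq1$. By Theorem~\ref{thm:mahler}, $\Z^{k}$ has a basis $b^{j}=(b^{j}_{1},\dots,b^{j}_{k})$ with $\|b^{j}_{i}\|\leq k\cdot k!\,W_{j}$ and $D(b^{j}_{i})\leq k\cdot k!\,2^{-j}$.

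Let $[x]_{j}\in\Z^{k}$ be obtained by rounding the coordinates of $x$ in the basis $b^{j}$ to nearest integers. For $q\in\N$,
\begin{equation}\label{eq:round}
\text{the coordinates of }[qx]_{j}-q[x]_{j}\text{ in the basis } b^{j}\text{ have modulus at most } q.
\end{equation}
Call a vector \emph{$j$-small} if its norm is $O(W_{j+1})$ and its seminorm $D$ is $O(2^{-j})$, with constants depending only on $k$. The vectors $b^{j}_{i}$, $b^{j+1}_{i}$, $x-[x]_{j}$ and $[x]_{j+1}-[x]_{j}$ are $j$-small for all $x$. By Cramer's rule, their coordinates in the basis $b^{j}$ have modulus at most $c_{1}W_{j+1}^{k}$, for some $c_{1}=c_{1}(k)\geq1$.

\smallskip
\emph{Step 2: phases.} Let $\gamma\coloneqq1$ if $\alpha=1$, and otherwise choose $\gamma>1$ with $\gamma^{3}<\alpha$. Put
\[
s\coloneqq2k+1,\qquad P_{m}\coloneqq\lceil2^{\gamma^{m}}\rceil,\qquad
Q_{m}\coloneqq(2s+2\cdot5^{s}+2)P_{m},\qquad t_{m+1}\coloneqq Q_{m}t_{m},
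\]
where $t_{0}>0$ is fixed below. Let $l_{j}$ be the least $l$ with $P_{0}\cdots P_{l-1}>2c_{1}W_{j+2}^{k}$. Then $l_{j}=O(\ln W_{j+2})$ if $\alpha=1$, and $l_{j}=O(\ln\ln W_{j+2})$ if $\alpha>1$. By (3),
\begin{equation}\label{eq:sum}
\sum_{j}2^{-j}(l_{j}+1)<\infty.
\end{equation}
Set $m_{0}\coloneqq0$ and $m_{j+1}\coloneqq m_{j}+l_{j}+1$. Phase $j$ consists of the levels $m$ with $m_{j}\leq m<m_{j+1}$. By the choice of $l_{j-1}$, we have $t_{m}\geq t_{0}W_{j+1}/W_{1}$ throughout phase $j$; for $j=0$ this is trivial.

For phase $j$ define the targets
\[
g_{0}\coloneqq[t_{m_{j+1}}\lambda]_{j+1}-[t_{m_{j+1}}\lambda]_{j}\qquad\text{and}\qquad g_{i}\coloneqq b^{j+1}_{i}\quad(1\leq i\leq k).
\]
For $m$ in this phase, put $z_{m}\coloneqq[t_{m}\lambda]_{j}$. Let $r_{m,1},\dots,r_{m,s}$ be the list consisting of $b^{j}_{1},\dots,b^{j}_{k}$ and the $k+1$ vectors
\[
\big[g_{i}/(P_{m}P_{m+1}\cdots P_{m_{j+1}-2})\big]_{j}\qquad(0\leq i\leq k).
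\]
At the first level of the phase these $k+1$ vectors vanish, by the choice of $l_{j}$. At the last level the product is empty, and they equal the targets. All $r_{m,i}$, and also $z_{m}-t_{m}\lambda$, are $j$-small.

Each $r_{m+1,i}$ is an integer combination of $r_{m,1},\dots,r_{m,s}$ with coefficients of modulus at most $P_{m}$. Likewise $z_{m+1}-Q_{m}z_{m}$ is such a combination with coefficients of modulus at most $Q_{m}$. Within a phase, both claims follow from \eqref{eq:round}. At a change of phase, the new list consists of old targets and zeros, and $z_{m+1}=[Q_{m}t_{m}\lambda]_{j}+g_{0}$.

\smallskip
\emph{Step 3: words.} Let $\mathcal{A}\coloneqq\{-2,\dots,2\}^{s}$. For $a\in\mathcal{A}$ set $v_{m}(a)\coloneqq z_{m}+\sum_{i}a_{i}r_{m,i}$. In phase $j$ we have $D(v_{m}(a))=O(2^{-j})$ and $\|v_{m}(a)-t_{m}\lambda\|=O(W_{j+1})$. We may therefore fix $t_{0}$ so large that
\[
t_{m}\lambda/2\leq v_{m}(a)\leq2t_{m}\lambda\qquad\text{entrywise, for all } m\text{ and } a.
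\]
By Step 2, $v_{m+1}(a)=Q_{m}z_{m}+\sum_{i}y_{i}r_{m,i}$ with integers $y_{i}$ satisfying
\[
|y_{i}|\leq Q_{m}+2sP_{m}\leq2(Q_{m}-5^{s}-1).
\]
So $(y_{i})$ is a sum of $Q_{m}-5^{s}-1$ elements of $\mathcal{A}$. Adjoin one copy of each element of $\mathcal{A}$ and one further copy of $0$; this does not change the sum. We obtain $Q_{m}$ letters $a'$ whose vectors $v_{m}(a')$ add up to $v_{m+1}(a)$.

Arrange these letters in a word $\zeta_{m}(a)$ which begins and ends with $0$. To order the inner letters, apply Theorem~\ref{thm:steinitz}, in $\R^{k}/\R\lambda$ with the norm $D$, to their vectors minus the mean of these vectors. Since each vector and the total have seminorm $O(2^{-j})$, so does every partial sum of the $v_{m}(a')$ along $\zeta_{m}(a)$.

Let $w_{0}(a)$ be any word over $\{1,\dots,k\}$ with $\ab(w_{0}(a))=v_{0}(a)$. Let $w_{m+1}(a)$ be the concatenation of the words $w_{m}(a')$ along $\zeta_{m}(a)$. Then $\ab(w_{m}(a))=v_{m}(a)$, and so $t_{m}/2\leq|w_{m}(a)|\leq2t_{m}$. The words $w_{m}(0)$ are nested prefixes of an infinite word $u$. A prefix of $u$ decomposes into one initial segment of some $\zeta_{m}(a)$ for each level $m$, followed by a prefix of some $w_{0}(a)$. By \eqref{eq:sum}, $D(\ab(u|_{n}))$ is bounded. Hence $\|\ab(w)-|w|\lambda\|$ is bounded over the factors $w$ of $u$.

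\smallskip
\emph{Step 4: repetitivity.} Let $n>t_{0}/2$, and choose $m\geq1$ with $t_{m-1}<2n\leq t_{m}$. A factor of $u$ of length $n$ lies in two consecutive blocks $w_{m}(a')w_{m}(a'')$. Either $a'a''$ occurs in some $\zeta_{m}(a)$, or $a'=a''=0$. Each word $\zeta_{m+1}(a)$ contains all letters, and each word $\zeta_{m}(a)$ begins and ends with $0$. So in both cases the factor occurs in every block of level $m+2$. Therefore the orbit closure of $u$ is minimal, and $R(n)\leq4t_{m+2}$.

If $\alpha=1$, then $t_{m+2}/t_{m-1}$ is constant. If $\alpha>1$, then $\ln t_{m+2}/\ln t_{m-1}$ tends to $\gamma^{3}<\alpha$. In either case $R(n)=O(n^{\alpha})$.
\end{proof}

\end{document}
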